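\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{On the Controllability of a Fluid--Plate System\\ by a Localized Force on the Plate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a viscous incompressible fluid in a periodic channel of dimension two or three whose upper wall is a damped elastic plate. The only control is a scalar force applied on an arbitrary open part of the plate. We first show that a state of the linearized system can be brought to rest if and only if the horizontally solenoidal part of its velocity vanishes, and that the cost is at most $e^{C/T}$. The proof uses the method of moments on each Fourier mode, followed by the Lebeau--Robbiano strategy. The linearization thus misses an infinite-dimensional family of flows. We then prove that the nonlinear free boundary system is nevertheless locally null controllable in any time. The missing directions are reached through the tangential flow created by short waves on the plate, which we insert at each step of the Lebeau--Robbiano iteration. For every $s<1/2$, data of size $\eps\le e^{-C/T}$ are driven to rest by a control of size $\eps^s$. This fails for $s>1/2$.
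\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Motivation}
The Navier--Stokes equations coupled with a damped beam or plate on part of the boundary form a standard model for flow in a vessel with a compliant wall. Weak solutions were constructed in \cite{CDEG05} and local strong solutions in \cite{BdV04,Leq11}. In the two-dimensional periodic channel, strong solutions are global \cite{GH16}.

In such a device the wall is the part that can be actuated. Whether the whole system can be controlled through the structure alone is a question that goes back to Lions and Zuazua \cite{LZ96}. The known answers concern approximate controllability of linear models and stabilization. The known null controllability results all use a force inside the fluid. We prove here that, in the periodic channel, one scalar force on a small piece of the wall is enough for local null controllability, in dimensions two and three.

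\subsection{Problem formulation}
Let $d\in\{2,3\}$, $\T=(\mathbb R/2\pi\mathbb Z)^{d-1}$ and $\Omega=\T\times(0,1)$. Points are written $(x,y)$ and vectors $u=(u_H,u_d)$, with $u_H\in\mathbb R^{d-1}$. The vertical unit vector is $e_d$. If $\eta(t,x)$ is the displacement of the plate, the fluid fills $\Omega_\eta=\{0<y<1+\eta\}$. Given a nonempty open set $\omega\subset\T$, consider
\begin{equation}\label{NL}
\begin{cases}
\pa_tu+(u\cdot\nabla)u-\dv\sigma(u,p)=0,\quad \dv u=0&\text{in }\Omega_{\eta(t)},\\
u(t,x,0)=0,\quad u(t,x,1+\eta)=\pa_t\eta\,e_d&\text{on }(0,T)\times\T,\\
\pa_t^2\eta+E\eta-\gamma\Delta_x\pa_t\eta=-\big(\sigma(u,p)\mathbf n\big)\big|_{y=1+\eta}\cdot e_d+\mathbf 1_\omega q&\text{on }(0,T)\times\T.
\end{cases}
\end{equation}
Here $\sigma(u,p)=2\nu D(u)-pI$, where $D(u)$ is the symmetric gradient, $\mathbf n=(-\nabla_x\eta,1)$, and $E=\alpha\Delta_x^2-\beta\Delta_x$. The constants satisfy $\nu,\alpha,\gamma>0$ and $\beta\ge0$. The control is the scalar function $q$. The volume of the fluid is conserved, and we normalize it by $\int_\T\eta=0$.

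We transport the fluid to $\Omega$ by the usual Piola transform. With $\tilde u(t,x,y)=u(t,x,(1+\eta)y)$, set
\begin{equation}\label{piola}
v_H=(1+\eta)\tilde u_H,\qquad v_d=\tilde u_d-y\nabla_x\eta\cdot\tilde u_H,\qquad P(t,x,y)=p(t,x,(1+\eta)y).
\end{equation}
Then $\dv v=0$, and $v$ has the same boundary values as $u$. The state $z=(v,\eta,\pa_t\eta)$ lives in
\[
\V=\Big\{(v,\eta,\xi)\in H^1(\Omega)^d\times H^3(\T)\times H^1(\T):\ \dv v=0,\ v|_{y=0}=0,\ v|_{y=1}=\xi e_d,\ \textstyle\int_\T\eta=0\Big\}.
\]
For $\eta$ small in $H^3(\T)$, the $H^1$ norms of $u$ and $v$ are equivalent. The linearization of \eqref{NL} at rest is the following system with $F=0$ and $G=\mathbf 1_\omega q$:
\begin{equation}\label{L}
\begin{cases}
\pa_tv-\nu\Delta v+\nabla P=F,\quad\dv v=0&\text{in }(0,T)\times\Omega,\\
v|_{y=0}=0,\quad v|_{y=1}=\pa_t\eta\,e_d&\text{on }(0,T)\times\T,\\
\pa_t^2\eta+E\eta-\gamma\Delta_x\pa_t\eta=P|_{y=1}+G&\text{on }(0,T)\times\T,\\
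z(0)=z_0.
\end{cases}
\end{equation}
Let $\mathbb P_x$ be the orthogonal projection of $L^2(\T)^{d-1}$ onto divergence-free fields, constants included. Define
\[
\Pi v=(\mathbb P_xv_H,0),\qquad \Pi z=(\Pi v,0,0).
\]
If $d=2$, then $\Pi v$ is the mean flow along the channel. If $d=3$, it carries the mean flow and the whole vertical vorticity. Our first result describes what the linearized system can do.

\begin{theorem}\label{thm:lin}
Let $T>0$ and $z_0\in\V$. There is $q\in L^2((0,T)\times\omega)$ such that the solution of \eqref{L} with $F=0$ and $G=\mathbf 1_\omega q$ satisfies $z(T)=0$ if and only if $\Pi z_0=0$. In that case, for $T\le1$, one can take
\[
\norm{q}_{L^2((0,T)\times\omega)}\le e^{C/T}\norm{z_0}_\V,
\]
with $C$ independent of $T$ and $z_0$.
\end{theorem}

The proof is completed in Section~\ref{sec:lin}. Our main result says that the obstruction disappears for the nonlinear system.

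\begin{theorem}\label{thm:nl}
Let $d\in\{2,3\}$, let $\omega\subset\T$ be nonempty and open, and let $0<s<1/2$. There is $C>0$ with the following property. For every $T\in(0,1]$ and every $z_0\in\V$ with $\norm{z_0}_\V\le e^{-C/T}$, there is a control $q$ with
\[
\norm{q}_{L^2((0,T)\times\omega)}\le\norm{z_0}_\V^{\,s}
\]
such that \eqref{NL} has a unique strong solution on $[0,T]$ starting from $z_0$, and
\[
u(T)=0,\qquad\eta(T)=0,\qquad\pa_t\eta(T)=0.
\]
In particular, \eqref{NL} is locally null controllable in every positive time.
\end{theorem}

Strong solutions are defined in Section~\ref{sec:wp}, and Theorem~\ref{thm:nl} is proved in Section~\ref{sec:nl}.

\begin{remark}\label{rem:sharp}
The statement is false for $s>1/2$. More precisely, fix $T\le1$ and $z_*\in\V$ with $\Pi z_*\ne0$. For small $\eps$, every control that drives $\eps z_*$ to rest has norm at least $c\sqrt\eps$, where $c>0$ depends on $T$ and $z_*$; see Section~\ref{sec:end}. The theorem is local and uses both the periodic geometry and the damping $\gamma>0$. We make no claim about large data, closed cavities or undamped plates.
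\end{remark}

\subsection{Bibliographic comments on control problems for fluid--plate systems}
We first review the works in which the structure carries the control. Lions and Zuazua \cite{LZ96} studied the approximate controllability of a linear hydro-elastic model. It depends on a non-standard unique continuation property for the Stokes system, which Osses and Puel \cite{OP09} analysed near a corner. Raymond \cite{Ray10} stabilized the two-dimensional nonlinear system locally by a feedback acting in the beam equation.

As for null controllability, Lequeurre \cite{Leq13} treated a model with a finite-dimensional structure and a control in the fluid. The closest result to ours is due to Buffe and Takahashi \cite{BT23}. Using Carleman estimates, they proved local null controllability of the two-dimensional Navier--Stokes and damped beam system with two localized controls: a vector force in the fluid and a scalar force on the beam. Theorems~\ref{thm:lin} and~\ref{thm:nl} go further in three respects.
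\begin{itemize}
\item The force in the fluid is removed. To the best of our knowledge, no null controllability result was available for \eqref{NL} with a control on the structure only, even for $\omega=\T$.
\item Dimension three is covered, still with one scalar control.
\item We identify the null controllable states of the linearized system. They have infinite codimension, so Theorem~\ref{thm:nl} cannot follow from linearization at rest.
\end{itemize}

\subsection{Strategy of the proofs of our main results}
We start from the method that Hern\'andez-Santamar\'ia and Majumdar \cite{HM25} apply to the Kuramoto--Sivashinsky equation in a cylinder, and which originates in \cite{BBGO14}. One expands in the eigenfunctions of the cross-section and solves each one-dimensional problem by moments, with constants that are uniform in the transverse frequency. A spectral inequality then localizes the control of the low modes, and dissipation takes care of the others. In our setting the steps are as follows.
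\begin{itemize}
\item[--] We control each nonzero Fourier mode of the linearized system. Complex-valued data are allowed here.
\begin{theorem}\label{thm:1d}
Let $k\in\mathbb Z^{d-1}\setminus\{0\}$ and $\tau\in(0,1]$. Let $z_0\in\V$ depend on $x$ only through the factor $e^{ik\cdot x}$, and assume $\Pi z_0=0$. There is $q_k\in L^2(0,\tau)$ such that the solution of \eqref{L} with $F=0$ and $G=q_k(t)e^{ik\cdot x}$ satisfies $z(\tau)=0$, and
\[
\norm{q_k}_{L^2(0,\tau)}\le|k|^4e^{C/\tau}\norm{z_0}_\V .
\]
The constant $C$ is independent of $k$, $\tau$ and $z_0$.
\end{theorem}

\item[--] Let $\pi_J$ denote the projection onto the frequencies $|k|\le J$ in $x$. We localize the controls by the spectral inequality on the torus \cite{LR95,JL99}.
\begin{theorem}\label{thm:spec}
For every nonempty open set $\omega_0\subset\T$ there is $C>0$ such that $\norm{g}_{L^2(\T)}\le e^{CJ}\norm{g}_{L^2(\omega_0)}$ whenever $J\ge1$ and $g=\pi_Jg$.
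\end{theorem}
Together with the decay $e^{-cJ^2t}$ of the remaining modes, this gives Theorem~\ref{thm:lin}.

\item[--] The same method shows that $\pi_J\Pi v$ could be cancelled if we were allowed to prescribe a \emph{tangential} velocity on $\omega\times\{1\}$. We are not allowed to. However, a wave of frequency $n$ and amplitude $(\eps/n)^{1/2}$ on the plate imitates any such velocity of size $\eps$, up to an error of order $\eps/n$. This is the mechanism of Taylor's swimming sheet \cite{Tay51}.

\item[--] We run the Lebeau--Robbiano iteration directly on the nonlinear system. One step consists of a wave that cancels $\pi_J\Pi z$, a linear control that cancels $\pi_J(I-\Pi)z$, and a period of free decay. We take $n$ to be a small power of $1/\eps$, and $J$ and $1/\tau$ proportional to $\log(1/\eps)$. The step then turns size $\eps$ into size $\eps^{1+\delta/2}$ for a fixed $\delta>0$, and the durations of the steps are summable.
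\end{itemize}
The last step replaces the source term method of \cite{LTT13}, used in \cite{HM25}, which requires a null controllable linearization.

\subsection{Bibliographic details for channel flows and quadratic terms}
For a rigid two-dimensional channel, Chowdhury, Mitra and Renardy \cite{CMR18} controlled the nonzero Fourier modes of the Stokes system by the normal velocity on the whole upper wall. Our Section~\ref{sec:spectrum} is a version of their spectral analysis, with the uniform bounds that we need. In the same setting, Chowdhury and Ervedoza \cite{CE19} used the quadratic term to stabilize the mean flow faster than the linearized equations permit. They rely on the power series method of Coron and Cr\'epeau \cite{CC04}, as we do.

Fast oscillations were used to create missing control directions for the Navier--Stokes equations in \cite{AS05}. Coron and Lissy \cite{CL14} controlled the three-dimensional equations in a fixed domain by one scalar interior force. Geshkovski and Maity \cite{GM23} combined Fourier modes with the Lebeau--Robbiano strategy for another free boundary problem, the Stefan problem. For an account of iteration schemes in time, see \cite{Mar26}.

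\subsection{Outline of the paper}
Section~\ref{sec:wp} contains the well-posedness results and the dissipation estimate. Section~\ref{sec:1d} solves the one-dimensional problems. In Section~\ref{sec:lin} we localize the controls and prove Theorem~\ref{thm:lin}. Section~\ref{sec:wave} computes the effect of a short wave, and Section~\ref{sec:nl} proves Theorem~\ref{thm:nl}.

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d,\nu,\alpha,\beta,\gamma,\omega$. We fix a smooth function $\vartheta$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes on $[1/2,\infty)$. We also fix $\chi\in C_c^\infty(\omega)$ with $\chi\ge0$ and $\chi=1$ on a ball $\omega_0$.

\section{Functional framework and well-posedness}\label{sec:wp}
Let $\X_T$ be the space of triples $Z=(v,P,\eta)$ such that $z=(v,\eta,\pa_t\eta)\in C([0,T];\V)$ and the following norm is finite:
\begin{align*}
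\norm{Z}_{\X_T}={}&\sup_{[0,T]}\norm{z(t)}_\V+\norm{v}_{L^2H^2}+\norm{\pa_tv}_{L^2L^2}+\norm{P}_{L^2H^1}\\
&+\norm{\eta}_{L^2H^4}+\norm{\pa_t\eta}_{L^2H^2}+\norm{\pa_t^2\eta}_{L^2L^2}.
\end{align*}
Here $L^2H^m$ stands for $L^2(0,T;H^m)$. A \emph{strong solution} of \eqref{NL} is a solution with $\eta>-1$ whose transform \eqref{piola} belongs to $\X_T$.

For $k\in\mathbb Z^{d-1}\setminus\{0\}$ we write
\[
\kappa=|k|\ge1,\qquad E_k=\alpha\kappa^4+\beta\kappa^2,\qquad \mathsf V[w]=\big(ik\,w'/\kappa^2,\,w\big).
\]
The fields $e^{ik\cdot x}\mathsf V[w](y)$ are exactly the divergence-free fields of frequency $k$ in the kernel of $\Pi$. A lifting of the boundary value $e_d$ is
\begin{equation}\label{lift}
\mathsf w=\mathsf V\big[\vartheta(\kappa(1-y))\big],\qquad \norm{\mathsf w}_{H^j(0,1)}\le C\kappa^j\quad(j=0,1,2).
\end{equation}

The following linear estimate is classical in two dimensions, see \cite{Ray10,Leq11}. We include a proof because we need the decay rate of each mode.

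\begin{proposition}\label{prop:lin}
Let $T\le1$, $z_0\in\V$, $F\in L^2L^2$ and $G\in L^2L^2$. Then \eqref{L} has a unique solution in $\X_T$, and
\begin{equation}\label{maxreg}
\norm{Z}_{\X_T}\le C\big(\norm{z_0}_\V+\norm{F}_{L^2L^2}+\norm{G}_{L^2L^2}\big).
\end{equation}
There is $c_1>0$ such that, if $F=0$, $G=0$ and $\pi_Jz_0=0$, then
\begin{equation}\label{diss}
\norm{z(t)}_\V\le Ce^{-c_1J^2t}\norm{z_0}_\V .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: Fourier modes.} The modes decouple. For $k=0$, the coefficients of $v_d$ and $\eta$ vanish, and the coefficient of $v_H$ solves a Dirichlet heat equation on $(0,1)$. The pressure is determined by $\pa_y\hat P=\hat F_d$ and $\hat P(1)=-\hat G$. The estimate for this mode is standard.

Let $k\ne0$. Let $V_k$ be the space of pairs $U=(\mathsf v,\xi)\in H^1(0,1)^d\times\mathbb C$ with
\[
ik\cdot\mathsf v_H+\mathsf v_d'=0,\qquad\mathsf v(0)=0,\qquad\mathsf v(1)=\xi e_d,
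\]
and let $H_k$ be its closure in $L^2(0,1)^d\times\mathbb C$. The closed form
\[
\mathfrak d(U)=\nu\int_0^1\big(|\mathsf v'|^2+\kappa^2|\mathsf v|^2\big)dy+\gamma\kappa^2|\xi|^2\ge c\kappa^2\norm U^2
\]
defines a self-adjoint operator $A_k$ on $H_k$. Test \eqref{L} against $V_k$. The pressure terms cancel, and $\pa_yv_d=-\dv_xv_H=0$ on $y=1$. We obtain
\begin{equation}\label{abs}
U'+A_kU+E_k\eta\,\mathsf b=\mathsf F,\qquad\eta'=\xi=\langle U,\mathsf b\rangle,
\end{equation}
where $\mathsf b$ and $\mathsf F$ are the projections of $(0,1)$ and $(\hat F,\hat G)$ onto $H_k$. This is a bounded perturbation of a self-adjoint problem, so it is well posed.

\textbf{Step 2: A Lyapunov function.} Let $W=(\mathsf w,1)\in V_k$. By \eqref{lift}, $\norm W\le C$ and $\mathfrak d(W)\le C\kappa^2$. For small $\delta_0>0$, the quantity
\[
\mathcal E=\norm U^2+E_k|\eta|^2+2\delta_0\kappa^2\operatorname{Re}\langle U,\eta W\rangle
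\]
is comparable to $\norm U^2+\kappa^4|\eta|^2$, uniformly in $k$. Moreover,
\[
\tfrac12\mathcal E'=-\mathfrak d(U)-\delta_0\kappa^2E_k|\eta|^2+\delta_0\kappa^2\operatorname{Re}\big(\langle U,\xi W\rangle-\mathfrak d(U,\eta W)\big)+\operatorname{Re}\langle\mathsf F,U+\delta_0\kappa^2\eta W\rangle .
\]
The third term is at most $(C\delta_0+\frac14)\mathfrak d(U)+C\delta_0^2\kappa^6|\eta|^2$. Fixing $\delta_0$ small gives
\[
\mathcal E'+c\kappa^2\mathcal E\le C\kappa^{-2}\norm{\mathsf F}^2 .
\]
Testing \eqref{abs} against $A_kU$ gives $\mathfrak d(U)'+\norm{A_kU}^2\le2\norm{\mathsf F}^2+C\kappa^4\mathcal E$. Also $\norm{A_kU}^2\ge c\kappa^2\mathfrak d(U)$. Hence, for $C_0$ large, $\mathcal G=\mathfrak d(U)+C_0\kappa^2\mathcal E$ satisfies
\begin{equation}\label{lyap}
\mathcal G'+c\kappa^2\mathcal G+\tfrac12\norm{A_kU}^2\le C\norm{\mathsf F}^2 .
\end{equation}

\textbf{Step 3: Summation.} The quantity $\mathcal G$ is comparable to the squared $\V$ norm of the mode. So \eqref{lyap} gives \eqref{diss}. Summing over $k$ and using \eqref{abs}, it also gives $z\in C([0,T];\V)$ and bounds all terms of $\norm Z_{\X_T}$ except $\norm v_{L^2H^2}$ and $\norm P_{L^2H^1}$.

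For almost every $t$, the field $v$ solves the stationary Stokes system with source $F-\pa_tv\in L^2$ and boundary value $\pa_t\eta\,e_d\in H^2(\T)$. Stokes regularity \cite{Tem} bounds $v$ in $H^2$ and $\nabla P$ in $L^2$. The additive constant in $P$ was fixed in Step 1. Testing \eqref{abs} against $W$ then recovers the plate equation.
\end{proof}

When $F=0$, applying $\Pi$ to \eqref{L} removes the pressure and the boundary value. Therefore, whatever $G$ is,
\begin{equation}\label{tor}
\Pi v(t)=e^{\nu t\Delta}\Pi v_0,
\end{equation}
where $e^{t\Delta}$ is the Dirichlet heat semigroup of $\Omega$. The remainder $(I-\Pi)z$ solves \eqref{L} with the same $G$.

\begin{proposition}\label{prop:nl}
There is $r_0>0$ such that, for $T\le1$ and $\varrho:=\norm{z_0}_\V+\norm q_{L^2}\le r_0$, system \eqref{NL} has a unique strong solution $Z$. If $Z^{\rm lin}$ solves the linearized system with the same $z_0$ and $q$, then
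\begin{equation}\label{quad}
\norm Z_{\X_T}\le C\varrho,\qquad\norm{Z-Z^{\rm lin}}_{\X_T}\le C\varrho^2 .
\end{equation}
\end{proposition}

\begin{proof}
After transport to $\Omega$, the derivatives $\pa_t$, $\nabla_x$, $\pa_y$ become
\[
\pa_t-\frac{y\,\pa_t\eta}{1+\eta}\pa_y,\qquad\nabla_x-\frac{y\nabla_x\eta}{1+\eta}\pa_y,\qquad\frac1{1+\eta}\pa_y .
\]
Also $\tilde u_H=v_H/(1+\eta)$ and $\tilde u_d=v_d+y\nabla_x\eta\cdot v_H/(1+\eta)$.

Put $\zeta=(\eta,\nabla_x\eta)$. Since $\dim\T\le2$, we have $\norm\zeta_{L^\infty}\le C\norm Z_{\X_T}$. Let $f_1,f_2,f_3$ denote components of $v$, $\zeta$, $\nabla_x\zeta$ or $\pa_t\eta$. Each of them is bounded by $C\norm Z_{\X_T}$ in $L^\infty H^1\cap L^2H^2$. The momentum equation becomes the first equation of \eqref{L}, with a source $F(Z)$ that is a finite sum of terms. Each term is a smooth function of $(y,\zeta)$ times a component of one of
\[
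\zeta\,\pa_tv,\quad\zeta\,\nabla^2v,\quad\zeta\,\nabla P,\quad f_1f_2,\quad f_1\nabla f_2,\quad f_1f_2f_3 .
\]
By the embedding $H^1(\Omega)\subset L^6(\Omega)$, these products are bounded in $L^2L^2$ by the product of the $\X_T$ norms.

On the moving wall, set $g=\pa_yu_H=(1+\eta)^{-2}\pa_yv_H|_{y=1}$. Differentiating the boundary condition and using $\dv u=0$, we find
\[
\pa_{x_i}u_H=-g\,\pa_{x_i}\eta,\qquad\pa_yu_d=g\cdot\nabla_x\eta,\qquad\nabla_xu_d=\nabla_x\pa_t\eta-(g\cdot\nabla_x\eta)\nabla_x\eta .
\]
Hence
\begin{equation}\label{stress}
2D(u)\mathbf n=\big(\pa_yv_H|_{y=1}+\nabla_x\pa_t\eta,\ 0\big)+R,
\end{equation}
where $R$ is linear in $(\pa_yv_H|_{y=1},\nabla_x\pa_t\eta)$, with coefficients that are smooth in $\zeta$ and vanish at $\zeta=0$. The plate equation is thus the one in \eqref{L}, with $G=\mathbf 1_\omega q-\nu R_d$.

By the trace theorem and the bounds above, $\mathcal N(Z)=(F(Z),-\nu R_d)$ satisfies $\mathcal N(0)=0$ and
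\[
\norm{\mathcal N(Z)-\mathcal N(\tilde Z)}_{L^2L^2}\le C\big(\norm Z_{\X_T}+\|\tilde Z\|_{\X_T}\big)\|Z-\tilde Z\|_{\X_T}
\]
on a ball whose radius is independent of $T\le1$. The contraction principle and \eqref{maxreg} give a unique solution in a small ball, together with \eqref{quad}. Any other strong solution satisfies $\norm Z_{\X_t}\le C\varrho+C\norm Z_{\X_t}^2$ as long as this norm is small. The norm is continuous in $t$, so that solution stays in the ball.
\end{proof}

\section{Controllability of the one-dimensional problems}\label{sec:1d}

\subsection{The Stokes spectrum at a fixed frequency}\label{sec:spectrum}
Fix $k\ne0$. The no-slip Stokes operator, restricted to the fields $e^{ik\cdot x}\mathsf V[w]$ with $w\in H_0^1(0,1)$, is self-adjoint with compact resolvent. Let $\mathsf e_l=\mathsf V[\phi_l]$, $l\ge1$, be an orthogonal basis of eigenfunctions. Denote the eigenvalues by $\mu_l$ and the associated pressures by $\mathsf p_l$.

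\begin{lemma}\label{lem:spec}
We have $\mu_l=\nu(\kappa^2+\theta_l^2)$ with $l\pi<\theta_l<(l+1)\pi$ and $\theta_{l+1}-\theta_l\ge c$. The $\phi_l$ can be taken real and normalized so that
\[
\norm{\mathsf e_l}_{L^2(0,1)}\le C(1+\mu_l),\qquad|\mathsf p_l(1)|\ge c .
\]
The constants are independent of $k$ and $l$.
\end{lemma}

\begin{proof}
The energy identity gives $\mu>\nu\kappa^2$, so $\mu=\nu(\kappa^2+\theta^2)$ with $\theta>0$. Eliminating the pressure, we get
\[
(\pa_y^2-\kappa^2)(\pa_y^2+\theta^2)\phi=0,\qquad\phi=\phi'=0\ \text{ at }y=0,1,\qquad\mathsf p(1)=\nu\kappa^{-2}\phi'''(1).
\]
We may take $\phi$ even or odd in $Y=y-\frac12$. Up to a factor, the condition $\phi(1)=0$ leaves
\[
\phi=\cos\theta Y-\cos\tfrac\theta2\,\frac{\cosh\kappa Y}{\cosh(\kappa/2)}\qquad\text{or}\qquad\phi=\sin\theta Y-\sin\tfrac\theta2\,\frac{\sinh\kappa Y}{\sinh(\kappa/2)} .
\]
Let $\mathsf t=\tanh(\kappa/2)\ge\tanh\frac12$. The condition $\phi'(1)=0$ reads
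\[
\theta\sin\tfrac\theta2=-\kappa\mathsf t\cos\tfrac\theta2\qquad\text{or}\qquad\theta\cos\tfrac\theta2=\kappa\mathsf t^{-1}\sin\tfrac\theta2,
\]
respectively. Equivalently, for some integer $l\ge0$,
\[
\theta+2\arctan(a_l/\theta)=(l+1)\pi,\qquad a_l=\kappa\mathsf t\ \ (l\text{ odd}),\qquad a_l=\kappa/\mathsf t\ \ (l\text{ even}).
\]
Any solution lies in $(l\pi,(l+1)\pi)$. There is none for $l=0$, because $\theta\cot\frac\theta2<2<\kappa\coth\frac\kappa2$ on $(0,\pi)$. For $l\ge1$ there is exactly one, since the left side has derivative at least $1-1/\theta>0$. With $r=\kappa/\theta_l$,
\[
\theta_{l+1}-\theta_l\ge\pi-2\big(\arctan(r/\mathsf t)-\arctan(r\mathsf t)\big)\ge\pi-2\arctan\frac1{2\mathsf t}\ge c .
\]
The formulas for $\phi$ give $|\phi_l|\le2$ and $|\phi_l'|\le C(\theta_l+\kappa)$, which bounds $\mathsf e_l$. In both cases they also give
\[
|\phi_l'''(1)|=(\theta_l^2+\kappa^2)\frac{\theta_la_l}{\sqrt{\theta_l^2+a_l^2}}\ge c\kappa^2 .\qedhere
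\]
\end{proof}

\subsection{The moment problem}
We use the following result on biorthogonal families. It is \cite[Theorem V.6.43]{Boy23} with exponent $1/2$, in the form recalled in \cite[Section 3]{HM25}. See \cite{FR71,BBGO14} for earlier versions.

\begin{theorem}\label{thm:bio}
Let $\Lambda\subset(0,\infty)$ satisfy $\#(\Lambda\cap(0,r])\le K_0\sqrt r$ for all $r>0$, and $|\lambda-\lambda'|\ge\rho>0$ for distinct elements. There is $K$, depending only on $K_0$ and $\rho$, such that for every $T>0$ there are $g_\lambda\in L^2(0,T)$ with
\[
\int_0^Tg_\lambda(t)e^{-\lambda't}dt=\delta_{\lambda,\lambda'}\quad(\lambda,\lambda'\in\Lambda),\qquad\norm{g_\lambda}_{L^2(0,T)}\le Ke^{K\sqrt\lambda+K/T}.
\]
\end{theorem}

We need smooth controls with a prescribed integral. For this reason we add the exponent $0$ and mollify.

\begin{lemma}\label{lem:mom}
Let $\mu_0=0$ and $\mu_l=\nu(\kappa^2+\theta_l^2)$ for $l\ge1$, where $\kappa\ge0$, $\theta_l\ge l\pi$ and $\theta_{l+1}-\theta_l\ge c_0>0$. Let $\tau\in(0,1]$, and let $(m_l)_{l\ge0}$ satisfy $|m_l|\le(1+\mu_l)e^{\mu_l\tau/2}$. There is a smooth function $g$, supported in $[\tau/8,7\tau/8]$, such that
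\[
\int_0^\tau g(t)e^{\mu_lt}dt=m_l\quad(l\ge0),\qquad\norm g_{C^4}\le e^{C/\tau}.
\]
Here $C$ depends only on $\nu$ and $c_0$.
\end{lemma}

\begin{proof}
The family $\{1+\mu_l\}$ satisfies the hypotheses of Theorem~\ref{thm:bio}, uniformly in $\kappa$. Multiplying its biorthogonal functions by $e^{-t}$, we obtain $g_l\in L^2(0,\tau/2)$, extended by zero, with
\[
\int g_l(t)e^{-\mu_jt}dt=\delta_{jl},\qquad\norm{g_l}_{L^2}\le e^{C\sqrt{\mu_l}+C/\tau}.
\]
Let $\rho_\tau(t)=\tau^{-1}\rho_1(t/\tau)$, where $\rho_1$ is an even nonnegative mollifier supported in $[-\frac18,\frac18]$. Then $r_l=\int\rho_\tau e^{\mu_lt}dt\ge1$. Set
\[
\tilde g(t)=\sum_{l\ge0}\frac{m_l}{r_l}e^{-3\mu_l\tau/4}g_l(3\tau/4-t),\qquad g=\rho_\tau*\tilde g .
\]
By Young's inequality, $C\sqrt{\mu_l}\le\mu_l\tau/8+C'/\tau$. Since $\mu_l\ge\nu\pi^2l^2$, it follows that
\[
\norm{\tilde g}_{L^2}\le e^{C/\tau}\sum_l(1+\mu_l)e^{-\mu_l\tau/8}\le e^{C''/\tau}.
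\]
The $l$-th moment of $\tilde g$ is $m_l/r_l$. Convolution multiplies it by $r_l$, and the $C^4$ bound costs only a power of $1/\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1d}}
Write $z_0=e^{ik\cdot x}(\mathsf v_0,\eta_0,\xi_0)$. We first choose the velocity of the plate, and then read the force from the plate equation.

Let $\xi$ be a smooth function on $[0,\tau]$ with $\xi(0)=\xi_0$. Let $e^{ik\cdot x}(\mathsf v,\mathsf P)$ solve the Stokes system with initial value $e^{ik\cdot x}\mathsf v_0$, equal to zero on $y=0$ and to $e^{ik\cdot x}\xi e_d$ on $y=1$. The field $\mathsf v$ has the form $\mathsf V[w]$. Subtract $\xi\mathsf w$, with $\mathsf w$ from \eqref{lift}. The $L^2$ regularity of the no-slip Stokes problem \cite{Tem} then gives
\begin{equation}\label{press}
\norm{\mathsf P(\cdot,1)}_{L^2(0,\tau)}\le C\kappa^2\big(\norm\xi_{H^1(0,\tau)}+\norm{z_0}_\V\big).
\end{equation}
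Integration by parts, with $\phi_l'(1)=0$, yields
\[
\frac d{dt}\langle\mathsf v,\mathsf e_l\rangle=-\mu_l\langle\mathsf v,\mathsf e_l\rangle+\mathsf p_l(1)\,\xi .
\]
Put $\eta(t)=\eta_0+\int_0^t\xi$. We ask that $\xi(\tau)=0$ and
\begin{equation}\label{moments}
\int_0^\tau\xi\,dt=-\eta_0,\qquad\int_0^\tau\xi e^{\mu_lt}dt=-\frac{\langle\mathsf v_0,\mathsf e_l\rangle}{\mathsf p_l(1)}\quad(l\ge1).
\end{equation}
Then $\eta(\tau)=0$. Moreover, $\mathsf v(\tau)$ vanishes on the boundary and is orthogonal to every $\mathsf e_l$, so $\mathsf v(\tau)=0$.

Look for $\xi=\xi_0\vartheta(t/\tau)+g$. By Lemma~\ref{lem:spec}, conditions \eqref{moments} prescribe moments of $g$ that are bounded by $C(1+\mu_l)e^{\mu_l\tau/2}\norm{z_0}_\V$. Lemma~\ref{lem:mom} provides $g$, and $\norm\xi_{H^1}\le e^{C/\tau}\norm{z_0}_\V$. Finally, define
\[
q_k=\xi'+\gamma\kappa^2\xi+E_k\eta-\mathsf P(\cdot,1).
\]
With this force, $e^{ik\cdot x}(\mathsf v,\mathsf P,\eta)$ is the solution of \eqref{L}. The bound on $q_k$ follows from \eqref{press}. \qed

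\subsection{The heat equation with a boundary value}
The next lemma says that the boundary value $b'$ at $y=1$ drives the solution of $\pa_tm=\nu(\pa_y^2-\kappa^2)m$ to zero. We state it in terms of moments.

\begin{lemma}\label{lem:heat}
Let $\kappa\ge0$, $\tau\in(0,1]$ and $m\in L^2(0,1)$. There is a smooth function $b$, supported in $[\tau/8,7\tau/8]$, with $\norm b_{C^4}\le e^{C/\tau}\norm m_{L^2}$ and
\[
\nu l\pi(-1)^l\int_0^\tau b'(t)e^{\nu(\kappa^2+l^2\pi^2)t}dt=\int_0^1m(y)\sin(l\pi y)\,dy\qquad(l\ge1).
\]
The constant $C$ is independent of $\kappa$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mom} with $\theta_l=l\pi$ and $m_0=0$ to obtain $g$, and let $b(t)=\int_0^tg$. Since $\int g=0$, the function $b$ is supported in the same interval as $g$.
\end{proof}

\section{Controllability of the linearized system}\label{sec:lin}

\subsection{Partial controllability}
For $J\ge1$, the operator $\pi_J\chi\pi_J$ is self-adjoint on the range of $\pi_J$. By Theorem~\ref{thm:spec} it is bounded below by $e^{-CJ}$. Set $\mathcal R_J=\chi\,(\pi_J\chi\pi_J)^{-1}$. For $g=\pi_Jg$ we have
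\begin{equation}\label{R}
\pi_J\mathcal R_Jg=g,\qquad\supp\mathcal R_Jg\subset\supp\chi,\qquad\norm{\mathcal R_Jg}_{C^4(\T)}\le e^{CJ}\norm g_{L^2(\T)} .
\end{equation}

\begin{proposition}\label{prop:low}
Let $J\ge1$, $\tau\in(0,1]$ and $z_0\in\V$. There is a control $q$, supported in $\omega$, with $\norm q_{L^2}\le e^{C(J+1/\tau)}\norm{z_0}_\V$, such that the solution of the linearized system satisfies $\pi_J(I-\Pi)z(\tau)=0$.
\end{proposition}

\begin{proof}
The mode $k=0$ of $(I-\Pi)z$ is always zero. Apply Theorem~\ref{thm:1d} to the modes $0<|k|\le J$ of $(I-\Pi)z_0$, and take
\[
q=\mathcal R_J\sum_{0<|k|\le J}q_k(t)e^{ik\cdot x}.
\]
By \eqref{R}, these modes receive exactly the forces $q_k$. The system has real coefficients, so for real data we may replace $q$ by its real part.
\end{proof}

We now prepare the control of $\Pi v$. A \emph{test field} is a smooth field $\varphi=(\varphi_H,0)$ on $[0,\tau]\times\T\times\mathbb R$ that is odd and $2$-periodic in $y$ and satisfies
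\[
\dv_x\varphi_H=0,\qquad\pa_t\varphi+\nu\Delta\varphi=0 .
\]
It vanishes on $y=0$ and on $y=1$. We write $\psi=\pa_y\varphi_H|_{y=1}$, so that $\dv_x\psi=0$. We denote by $|\varphi|_2$ the supremum of $\varphi$ and of its space derivatives of order at most two.

\begin{proposition}\label{prop:slip}
Let $J\ge1$, $\tau\in(0,1]$ and $v_0\in L^2(\Omega)^d$. There is a smooth function $b$ with values in $\mathbb R^{d-1}$, supported in $[\tau/8,7\tau/8]\times\supp\chi$, such that $\norm b_{C^4}\le e^{C(J+1/\tau)}\norm{v_0}_{L^2}$ and
\begin{equation}\label{slip}
\int_\Omega v_0\cdot\varphi(0)=\nu\int_0^\tau\!\!\int_\T\pa_tb\cdot\psi
\end{equation}
for every test field with $\varphi=\pi_J\varphi$.
\end{proposition}

\begin{proof}
For $|k|\le J$, apply Lemma~\ref{lem:heat} with $\kappa=|k|$ to each component of the $k$-th Fourier coefficient of $v_{0,H}$. This gives vector functions $b_k(t)$. Let $b$ be the real part of $\mathcal R_J\sum_{|k|\le J}b_k(t)e^{ik\cdot x}$. By \eqref{R}, identity \eqref{slip} holds when $\varphi_H$ is a constant vector times
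\[
e^{\nu(|k|^2+l^2\pi^2)t}\,e^{-ik\cdot x}\sin(l\pi y),\qquad|k|\le J,\quad l\ge1 .
\]
A test field with $\varphi=\pi_J\varphi$ is a rapidly convergent series of such terms.
\end{proof}

\subsection{The Lebeau--Robbiano approach and the proof of Theorem~\ref{thm:lin}}
If $z(T)=0$, then $e^{\nu T\Delta}\Pi v_0=0$ by \eqref{tor}. The heat semigroup is injective, so $\Pi z_0=0$.

Conversely, let $\Pi z_0=0$. Then $\Pi z$ remains zero. We may assume $T\le1$, since the system stays at rest when the control is extended by zero. For $j\ge0$ put
\[
\tau_j=2^{-j-2}T,\qquad J_j=K/\tau_j,\qquad t_0=0,\qquad t_{j+1}=t_j+2\tau_j,
\]
with $K\ge1$ to be chosen. Then $t_j\to T$. On $(t_j,t_j+\tau_j)$ use the control of Proposition~\ref{prop:low} with $J=J_j$. On $(t_j+\tau_j,t_{j+1})$ use no control. By \eqref{maxreg} and \eqref{diss}, there is $C_1\ge1$, independent of $K$, such that
\[
\norm q_{L^2((t_j,t_{j+1})\times\omega)}\le e^{C_1K/\tau_j}\norm{z(t_j)}_\V,\qquad\norm{z(t_{j+1})}_\V\le e^{(C_1K-c_1K^2)/\tau_j}\norm{z(t_j)}_\V .
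\]
Take $K\ge5C_1/c_1$. Since $\tau_{j-1}=2\tau_j$, we get $\norm{z(t_j)}_\V\le e^{-2C_1K/\tau_j}\norm{z_0}_\V$ for $j\ge1$. Consequently
\[
\norm q_{L^2}\le\Big(e^{C_1K/\tau_0}+\sum_{j\ge1}e^{-C_1K/\tau_j}\Big)\norm{z_0}_\V\le e^{C/T}\norm{z_0}_\V,
\]
and $z(T)=\lim_jz(t_j)=0$. \qed

\section{The tangential flow produced by an oscillating plate}\label{sec:wave}
From now on, $M$ denotes a quantity of the form $e^{C(J+1/\tau)}$, where $J\ge1$ and $\tau\le1$. The constant $C$ may increase from one occurrence to the next. It never depends on $J$, on $\tau$, or on the parameters $n$ and $\eps$ introduced below.

\subsection{The quadratic term}
For $Z\in\X_\tau$ and a test field $\varphi$, define
\[
Q(Z;\varphi)=\int_0^\tau\!\!\int_\Omega v\cdot(v\cdot\nabla)\varphi+\nu\int_0^\tau\!\!\int_\T\eta\;\pa_yv_H|_{y=1}\cdot\psi .
\]
This is a quadratic form in $Z$. By the trace theorem,
\begin{equation}\label{Qlip}
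|Q(Z;\varphi)-Q(\tilde Z;\varphi)|\le C|\varphi|_2\big(\norm Z_{\X_\tau}+\|\tilde Z\|_{\X_\tau}\big)\|Z-\tilde Z\|_{\X_\tau}.
\end{equation}

\begin{lemma}\label{lem:mom2}
Let $Z$ be a solution of \eqref{NL} on $[0,\tau]$ given by Proposition~\ref{prop:nl}. For every test field,
\[
\Big|\int_\Omega v(\tau)\cdot\varphi(\tau)-\int_\Omega v_0\cdot\varphi(0)-Q(Z;\varphi)\Big|\le C|\varphi|_2\big(\norm{z_0}_\V^2+\norm{z(\tau)}_\V^2+\norm Z_{\X_\tau}^3\big).
\]
\end{lemma}

\begin{proof}
We work in the moving domain, where $\varphi$ is defined and solves the backward heat equation. The wall moves with the fluid, and both $u$ and $\varphi$ vanish on $y=0$. The transport formula and two integrations by parts give
\begin{equation}\label{transport}
\frac d{dt}\int_{\Omega_\eta}u\cdot\varphi=\int_{\Omega_\eta}u\cdot(u\cdot\nabla)\varphi+\int_\T\big[\sigma(u,p)\mathbf n\cdot\varphi-2\nu D(\varphi)\mathbf n\cdot u\big]_{y=1+\eta}dx .
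\end{equation}
On the wall, $u=\pa_t\eta\,e_d$ and $\varphi_d=0$. The bracket therefore equals
\[
\big(P\nabla_x\eta+2\nu(D(u)\mathbf n)_H\big)\cdot\varphi_H+\nu\,\pa_t\eta\,\nabla_x\eta\cdot\pa_y\varphi_H .
\]
At $y=1+\eta$ we have $\varphi_H=\eta\psi+O(\eta^2|\varphi|_2)$ and $\pa_y\varphi_H=\psi+O(|\eta|\,|\varphi|_2)$. By \eqref{stress}, the bracket is
\[
\nu\big(\eta\,\pa_yv_H+\nabla_x(\eta\,\pa_t\eta)\big)\cdot\psi+O\Big(|\varphi|_2\,|\zeta|^2\big(|P|+|\pa_yv_H|+|\nabla_x\pa_t\eta|+|\pa_t\eta|\big)\Big),
\]
where $\zeta=(\eta,\nabla_x\eta)$ and the traces are taken on $y=1$. The gradient term integrates to zero because $\dv_x\psi=0$. The integral of the remainder over $(0,\tau)\times\T$ is at most $C|\varphi|_2\norm Z_{\X_\tau}^3$.

By \eqref{piola}, the volume term on the right of \eqref{transport} differs from $\int_\Omega v\cdot(v\cdot\nabla)\varphi$ by at most $C|\varphi|_2\norm\zeta_{L^\infty}\norm v_{L^2}^2$. Finally,
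\[
\int_{\Omega_\eta}u\cdot\varphi=\int_\Omega v_H\cdot\varphi_H(t,x,(1+\eta)y)=\int_\Omega v\cdot\varphi+O\big(|\varphi|_2\norm{z(t)}_\V^2\big).
\]
Integrating \eqref{transport} over $(0,\tau)$ proves the lemma.
\end{proof}

\subsection{Short waves on the plate}
For $\xi\in L^2(\T)$, let $S\xi$ be the stationary Stokes flow that vanishes on $y=0$ and equals $(\xi-\bar\xi)e_d$ on $y=1$, where $\bar\xi$ is the mean of $\xi$. Let $\Sigma\xi$ be the trace of its pressure on $y=1$, normalized to have mean zero.

\begin{lemma}\label{lem:steady}
For smooth $\xi$,
\[
\norm{S\xi}_{L^2(\Omega)}+\norm{\pa_y(S\xi)_H|_{y=1}+\nabla_x\xi}_{L^2(\T)}\le C\norm\xi_{L^2(\T)} .
\]
Moreover, $\Sigma$ is a Fourier multiplier whose symbol is bounded by $C|k|$.
\end{lemma}

\begin{proof}
We have $Se^{ik\cdot x}=e^{ik\cdot x}\mathsf V[w]$, where
\[
(\pa_y^2-\kappa^2)^2w=0,\qquad w(0)=w'(0)=w'(1)=0,\qquad w(1)=1 .
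\]
The function $w_\infty=(1+\kappa(1-y))e^{-\kappa(1-y)}$ satisfies this equation and the conditions at $y=1$. Its value and its derivative at $y=0$ are $O(\kappa^2e^{-\kappa})$. The elliptic estimate for the clamped problem loses only powers of $\kappa$, so $\norm{w-w_\infty}_{C^3[0,1]}\le Ce^{-\kappa/2}$.

It follows that $\mathsf V[w]$ is bounded uniformly in $k$. Since $w_\infty''(1)=-\kappa^2$, we get $ik\,w''(1)/\kappa^2=-ik+O(1)$. The symbol of $\Sigma$ is $\nu w'''(1)/\kappa^2=-2\nu\kappa+O(1)$.
\end{proof}

\begin{proposition}\label{prop:wave}
Let $b$ be smooth, $\mathbb R^{d-1}$-valued and supported in $[\tau/8,7\tau/8]\times\supp\chi$, with $\norm b_{C^4}\le M$. Let $n\ge1$ be an integer. There is a control $q^*$, supported in $\omega$, such that the solution $Z^*$ of the linearized system starting from rest satisfies
\begin{equation}\label{wave1}
\norm{q^*}_{L^2}\le Mn^4,\qquad\norm{z^*(\tau)}_\V\le M,
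\end{equation}
and, for every test field,
\begin{equation}\label{wave2}
\Big|Q(Z^*;\varphi)+\frac{\nu n}2\int_0^\tau\!\!\int_\T\pa_tb\cdot\psi\Big|\le M|\varphi|_2 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: The wave.} Fix $a_1\in C_c^\infty(0,1)$ equal to $1$ near $[\frac18,\frac78]$, and $a_2\in C_c^\infty(\omega)$ equal to $1$ near $\supp\chi$. Put $a(t,x)=a_1(t/\tau)a_2(x)$ and
\[
\eta^0=\sum_{j=1}^{d-1}\big(a\cos nx_j+b_j\sin nx_j\big),\qquad q^*=(\pa_t^2+E-\gamma\Delta_x\pa_t)\eta^0 .
\]
Then $q^*$ is supported in $\omega$ and $\norm{q^*}_{L^2}\le Mn^4$. Time derivatives produce no factor $n$, so
\begin{equation}\label{eta0}
\norm{\pa_t^j\eta^0}_{L^2L^2}\le M\qquad(0\le j\le3).
\end{equation}

\textbf{Step 2: An approximate solution.} Let $E^{-1}$ be the inverse of $E$ on functions of mean zero. Set
\[
\eta^1=E^{-1}\Sigma\pa_t\eta^0-\overline{\eta^0},\qquad\eta^a=\eta^0+\eta^1,\qquad v^a=S\pa_t\eta^a .
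\]
Let $P^a$ be the stationary pressure of $v^a$, so that $P^a|_{y=1}=\Sigma\pa_t\eta^a$. The operator $E^{-1}\Sigma$ maps $L^2(\T)$ into $H^3(\T)$. By \eqref{eta0},
\begin{equation}\label{eta1}
\norm{\pa_t^j\eta^1}_{L^2H^3}\le M\qquad(0\le j\le2).
\end{equation}
The triple $Z^a=(v^a,P^a,\eta^a)$ is smooth and vanishes near $t=0$ and $t=\tau$. Since $E\eta^1=\Sigma\pa_t\eta^0$, it solves \eqref{L} with
\[
F=S\pa_t^2\eta^a,\qquad G=q^*+\big(\pa_t^2\eta^1-\gamma\Delta_x\pa_t\eta^1-\Sigma\pa_t\eta^1\big).
\]
By Lemma~\ref{lem:steady}, \eqref{eta0} and \eqref{eta1}, both $F$ and $G-q^*$ are bounded by $M$ in $L^2L^2$. Hence \eqref{maxreg} gives
\[
\norm{Z^*-Z^a}_{\X_\tau}\le M .
\]
As $z^a(\tau)=0$, this proves \eqref{wave1}. Together with Lemma~\ref{lem:steady} and the trace theorem, it also gives
\begin{equation}\label{approx}
\norm{v^*}_{L^2L^2}+\norm{\eta^*-\eta^0}_{L^2H^1}+\norm{\pa_yv_H^*|_{y=1}+\nabla_x\pa_t\eta^0}_{L^2L^2}\le M .
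\end{equation}

\textbf{Step 3: The quadratic term.} By \eqref{eta0} and \eqref{approx},
\[
Q(Z^*;\varphi)=-\nu\int_0^\tau\!\!\int_\T\eta^*\,\nabla_x\pa_t\eta^0\cdot\psi+O(M|\varphi|_2).
\]
We may replace $\eta^*$ by $\eta^0$ in this integral. Indeed, $\dv_x\psi=0$, so
\[
\int_0^\tau\!\!\int_\T(\eta^*-\eta^0)\nabla_x\pa_t\eta^0\cdot\psi=-\int_0^\tau\!\!\int_\T\pa_t\eta^0\,\nabla_x(\eta^*-\eta^0)\cdot\psi=O(M|\varphi|_2).
\]
Next,
\[
\pa_{x_i}\pa_t\eta^0=n\big(\pa_tb_i\cos nx_i-\pa_ta\,\sin nx_i\big)+O(M)
\]
uniformly. Multiply by $\eta^0$. The non-oscillating part of order $n$ is
\[
\tfrac n2\big(a\,\pa_tb_i-b_i\,\pa_ta\big)=\tfrac n2\,\pa_tb_i,
\]
because $a=1$ near the support of $b$. The other terms of order $n$ are finitely many. Each has the form $n\,f(t,x)e^{in\,m\cdot x}$, with $m\in\mathbb Z^{d-1}\setminus\{0\}$ and $\norm f_{C^1}\le M$. After one integration by parts in $x$, its integral against $\psi_i$ is $O(M|\varphi|_2)$. This proves \eqref{wave2}.
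\end{proof}

\section{Local controllability for the nonlinear system}\label{sec:nl}

\subsection{One step of the iteration}

\begin{proposition}\label{prop:step}
There is $C_*>0$ with the following property. Let $J\ge1$, $\tau\in(0,\frac13]$, $\eps\in(0,1)$, and let $n\ge1$ be an integer. Put $M_*=e^{C_*(J+1/\tau)}$ and assume
\begin{equation}\label{small}
n^{26}\eps\le1,\qquad M_*n^4\eps^{1/2}\le r_0 .
\end{equation}
For every $z_0\in\V$ with $\norm{z_0}_\V\le\eps$, there is a control $q$ on $(0,3\tau)\times\omega$ such that the solution of \eqref{NL} satisfies
\[
\norm q_{L^2}+\norm Z_{\X_{3\tau}}\le M_*n^4\eps^{1/2},\qquad\norm{z(3\tau)}_\V\le M_*\Big(\frac\eps n+e^{-c_1J^2\tau}\Big).
\]
\end{proposition}

\begin{proof}
The symbol $M$ changes finitely many times below, and we take $M_*$ larger than all its values. The second condition in \eqref{small} then justifies each use of Proposition~\ref{prop:nl}.

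\textbf{Step 1: The interval $[0,\tau]$.} Let $b$ be given by Proposition~\ref{prop:slip} for the field $v_0/\eps$, so that $\norm b_{C^4}\le M$. Let $q^*$ and $Z^*$ be given by Proposition~\ref{prop:wave}. We apply the control
\[
q=Aq^*,\qquad A=(2\eps/n)^{1/2}.
\]
Then $\norm{z_0}_\V+\norm q_{L^2}\le Mn^4\eps^{1/2}$. By \eqref{maxreg} and \eqref{quad},
\begin{equation}\label{sizes}
\norm Z_{\X_\tau}+\norm{AZ^*}_{\X_\tau}\le Mn^4\eps^{1/2},\qquad\norm{Z-AZ^*}_{\X_\tau}\le Mn^8\eps .
\end{equation}
Using \eqref{wave1} and $n^{17}\eps\le1$, we obtain
\begin{equation}\label{z1}
\norm{z(\tau)}_\V\le MA+Mn^8\eps\le M(\eps/n)^{1/2}.
\end{equation}

Let $\varphi_*\in L^2(\Omega)^d$ satisfy $\varphi_*=\pi_J\Pi\varphi_*$ and $\norm{\varphi_*}_{L^2}\le1$. Extend $\varphi(t)=e^{\nu(2\tau-t)\Delta}\varphi_*$ to an odd $2$-periodic function of $y$. On $[0,\tau]$ this is a test field, and $|\varphi|_2\le M$ by the smoothing of the heat semigroup. By \eqref{wave2} and \eqref{slip},
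\[
Q(AZ^*;\varphi)=-\eps\nu\int_0^\tau\!\!\int_\T\pa_tb\cdot\psi+O(M\eps/n)=-\int_\Omega v_0\cdot\varphi(0)+O(M\eps/n).
\]
By \eqref{Qlip} and \eqref{sizes}, $|Q(Z;\varphi)-Q(AZ^*;\varphi)|\le Mn^{12}\eps^{3/2}$. Insert both estimates in Lemma~\ref{lem:mom2}. The initial datum cancels, and \eqref{sizes} and \eqref{z1} bound the remainder:
\[
\Big|\int_\Omega v(\tau)\cdot\varphi(\tau)\Big|\le M\Big(\frac\eps n+n^{12}\eps^{3/2}\Big)\le M\frac\eps n .
\]
The last inequality uses $n^{26}\eps\le1$. Taking the supremum over $\varphi_*$ bounds $e^{\nu\tau\Delta}\pi_J\Pi v(\tau)$ in $L^2(\Omega)$. One more application of the heat semigroup gives
\begin{equation}\label{torsmall}
\norm{e^{2\nu\tau\Delta}\pi_J\Pi v(\tau)}_{H^1(\Omega)}\le M\eps/n .
\end{equation}

\textbf{Step 2: The interval $[\tau,3\tau]$.} On $(\tau,2\tau)$ we apply the control of Proposition~\ref{prop:low} for the datum $z(\tau)$. On $(2\tau,3\tau)$ we apply no control. By \eqref{z1}, the datum and the control have norm at most $M(\eps/n)^{1/2}$.

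Let $z^{\rm lin}$ be the solution of the linearized system on $[\tau,3\tau]$ with the same datum and control. By \eqref{quad},
\[
\norm{z(3\tau)-z^{\rm lin}(3\tau)}_\V\le M\eps/n .
\]
We split $z^{\rm lin}(3\tau)$ into three parts.
\begin{itemize}
\item The part $\pi_J(I-\Pi)z^{\rm lin}$ vanishes at time $2\tau$, hence also at time $3\tau$.
\item The part $\pi_J\Pi z^{\rm lin}(3\tau)$ has norm at most $M\eps/n$, by \eqref{tor} and \eqref{torsmall}.
\item The part $(I-\pi_J)z^{\rm lin}$ has norm at most $M$ at time $2\tau$. By \eqref{diss}, its norm at time $3\tau$ is at most $Me^{-c_1J^2\tau}$.
\end{itemize}
This proves the bound on $z(3\tau)$. The bounds on $q$ and $Z$ follow from \eqref{sizes} and \eqref{quad}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nl}}\label{sec:end}
Constants may now depend on $s$. Fix $\delta\in(0,1/26]$ such that $s':=\frac12-5\delta>s$. Then fix $\lambda>0$ so small that
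\[
C_*\big(\lambda+c_1\lambda^2/2\big)\le\delta/4 .
\]
For small $\eps>0$, put $L=\log(1/\eps)$ and choose
\[
n=\lfloor\eps^{-\delta}\rfloor,\qquad J=\lambda L,\qquad\tau=\frac2{c_1\lambda^2L}.
\]
With these values,
\[
M_*\le\eps^{-\delta/4},\qquad e^{-c_1J^2\tau}=\eps^2,\qquad n^{26}\eps\le1,\qquad M_*n^4\eps^{1/2}\le\eps^{s'} .
\]
Hence there is $\eps_*>0$ such that Proposition~\ref{prop:step} applies for all $\eps\le\eps_*$. After decreasing $\eps_*$, it takes any state of norm at most $\eps$, in time $6/(c_1\lambda^2L)$, to a state of norm at most
\[
\eps^{-\delta/4}\big(2\eps^{1+\delta}+\eps^2\big)\le\eps^{1+\delta/2}.
\]
The control and the trajectory have norm at most $\eps^{s'}$.

Let $\eps_0=\norm{z_0}_\V$, which we may assume positive, and suppose $\eps_0\le\eps_*$. Apply this step successively with $\eps_j=\eps_0^{(1+\delta/2)^j}$, $j\ge0$. The total duration is
\[
T_*=\frac6{c_1\lambda^2\log(1/\eps_0)}\sum_{j\ge0}(1+\delta/2)^{-j}=\frac{C_2}{\log(1/\eps_0)} .
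\]
The norms of the successive controls and trajectories add up to at most $\sum_j\eps_j^{s'}$. This sum is at most $2\eps_0^{s'}\le\eps_0^s$ when $\eps_0$ is small. For $C$ large enough, the assumption $\eps_0\le e^{-C/T}$ with $T\le1$ implies all these smallness conditions, as well as $T_*\le T$.

The pieces match in $\V$ at the junction times, and their norms are summable. They therefore form a strong solution on $[0,T_*)$ with $z(t)\to0$ in $\V$ as $t\to T_*$. Extend the solution and the control by zero to $[0,T]$. The result is a strong solution of \eqref{NL}, unique by Proposition~\ref{prop:nl}, with $z(T)=0$ and $\norm q_{L^2}\le\norm{z_0}_\V^{\,s}$. \qed

\begin{proof}[Proof of Remark~\ref{rem:sharp}]
Let $q$ drive $\eps z_*$ to rest in time $T\le1$, and let $v_*$ be the velocity component of $z_*$. If $\eps\norm{z_*}_\V+\norm q_{L^2}>r_0$, the claim is clear for small $\eps$. Otherwise \eqref{quad} and \eqref{tor} give
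\[
\eps\norm{e^{\nu T\Delta}\Pi v_*}_{L^2}\le C\big(\eps\norm{z_*}_\V+\norm q_{L^2}\big)^2 .
\]
The norm on the left is positive. Hence $\norm q_{L^2}\ge c\sqrt\eps$ for small $\eps$.
\end{proof}

\end{document}
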